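\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathcal{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Leb}{\mathcal{L}^1}
\newcommand{\cd}{\mathrm{CD}}
\newcommand{\mcp}{\mathrm{MCP}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\geo}{\mathrm{Geo}}
\newcommand{\optgeo}{\mathrm{OptGeo}}

\begin{document}

\title[The Pointwise-to-Global Property of $\cd(K,N)$]{The Pointwise-to-Global Property of the Curvature-Dimension Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

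\begin{abstract}
We show that, under mild local regularity, the curvature-dimension condition can be checked at single points, up to errors $o(r^2)$, and only almost everywhere. The curvature bound may be any locally bounded Borel function $k$, and the resulting criterion is necessary and sufficient for a length space to be essentially non-branching and $\cd(k,N)$. This contains the globalization theorems of Cavalletti--Milman and Z.~Li, which are not used in the proof.
\end{abstract}

\maketitle

\section{Introduction}

Lott--Villani \cite{LV} and Sturm \cite{St} defined lower Ricci bounds for a metric-measure space $(X,d,\m)$ by an entropy inequality along Wasserstein geodesics, the condition $\cd(K,N)$. On an essentially non-branching (e.n.b.) length space it is enough to verify this inequality in a neighborhood of every point. This was proved by Cavalletti and Milman \cite{CM} when $\m(X)=1$, and by Li \cite{Li} for locally finite $\m$.

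On a manifold a Ricci bound is more than local. It is a condition at single points, it may vary with the point, and it need only be checked almost everywhere. We prove that the synthetic condition behaves in the same way.

We say that $X$ verifies $\cd(K,N)$ \emph{at a point} $x$ if, along some sequence of radii $r\to0$, the midpoint inequality holds in $B_r(x)$ up to an error $o(r^2)\,\m(B_r(x))^{1/N}$ (Definition~\ref{def:point}). We call $X$ \emph{admissible} if it satisfies three local regularity conditions which involve neither $K$ nor $N$ (Definition~\ref{def:adm}). For example, $X$ is admissible if each point has an e.n.b. neighborhood in which some $\cd(K',N')$ inequality holds, with $K'$ and $N'<\infty$ depending on the point. For a function $k$, $\cd(k,N)$ denotes the sharp condition with variable curvature of Ketterer \cite{Ket}.

\begin{theorem}[Pointwise-to-Global property]\label{thm:main}
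Let $(X,d)$ be a complete separable length space and $\m$ a locally finite Borel measure with full support. Let $N\in(1,\infty)$ and let $k\colon X\to\R$ be a locally bounded Borel function, for instance a constant $K$. The following are equivalent:
\begin{itemize}
\item[(a)] $X$ is admissible and verifies $\cd(k(x),N)$ at $\m$-almost every point $x$;
\item[(b)] $X$ is essentially non-branching and verifies $\cd(k,N)$.
\end{itemize}
\end{theorem}

An e.n.b. $\cd_{\loc}(K,N)$ space satisfies (a) with $k\equiv K$, at every point and with no error term. So Theorem~\ref{thm:main} contains \cite[Theorem 1.1]{Li}. None of the three conditions defining admissibility can be dropped (Section~\ref{sec:sharp}). For constant $K$ we obtain the following criteria.

\begin{corollary}\label{cor:const}
A space as in Theorem~\ref{thm:main} is e.n.b. and verifies $\cd(K,N)$ in each of the following cases.
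\begin{enumerate}
\item $X$ is locally e.n.b., and for every $x$ there are $r_j\to0$ and $\varepsilon_j\to0$ such that the $\cd(K,N)$ inequality holds in $B_{r_j}(x)$ with its right-hand side multiplied by $1-\varepsilon_jr_j^2$.
\item $X$ is admissible, and the $\cd(K,N)$ inequality holds in a neighborhood of almost every point.
\item $X$ is admissible and is covered, up to a null set, by countably many Borel sets, each of which is isomorphic (with the restricted distance and measure) to a Borel subset of an e.n.b. $\cd(K,N)$ space.
\item $X$ verifies $\mcp(K',N')$ for some $K',N'$, and it is locally e.n.b. and $\cd_{\loc}(K,N)$ outside a closed set of zero codimension-one Hausdorff measure.
\end{enumerate}
\end{corollary}

For variable curvature, Ketterer \cite{Ket} globalized the reduced condition $\cd^*(k,N)$, and Caputo, Nobili and Rossi \cite{CNR} localized $\cd(k,N)$ to transport rays. Theorem~\ref{thm:main} globalizes the sharp condition.

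\begin{corollary}\label{cor:var}
In the setting of Theorem~\ref{thm:main}, a locally e.n.b. space which verifies $\cd_{\loc}(k,N)$ or $\cd^*_{\loc}(k,N)$ verifies $\cd(k,N)$.
\end{corollary}

The dimension may vary too, as it does in the local conditions of \cite{ANRV}. The conclusion then takes the form of the ``L-Y'' decomposition of \cite{CM}.

\begin{theorem}\label{thm:LY}
Let $X$ be admissible, $k$ as above, and $n\colon X\to(1,\infty)$ Borel. Suppose that $X$ verifies $\cd(k(x),n(x))$ at $\m$-a.e. $x$. Then any two absolutely continuous measures in $\p_2(X)$ are joined by a unique optimal dynamical plan $\nu$. Its marginals have densities $\rho_t$ such that, for $\nu$-a.e. $\gamma$, the continuous version of $t\mapsto1/\rho_t(\gamma_t)$ on $(0,1)$ equals $L\,e^{y}$, where $L$ is concave, $y$ is semiconcave, and
\begin{equation}\label{eq:sharp}
y''+\frac{(y')^2}{n(\gamma_t)-1}+k(\gamma_t)\,\ell(\gamma)^2\le0\qquad\text{a.e. on }(0,1).
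\end{equation}
\end{theorem}

The one-dimensional model for Theorem~\ref{thm:main} is the classical convexity criterion of Schwarz and de la Vall\'ee Poussin in terms of pointwise second derivatives. Ricci bounds have been extended across small sets in several Riemannian situations, for example for glued Alexandrov spaces \cite{KKS} and for singular metrics on manifolds \cite{JSZ,AS}. No Riemannian structure is assumed here.

The proof has three steps. First we obtain uniqueness and absolute continuity of interpolations. We localize arguments of \cite{CH,RS,CMo,Kell} and cross the exceptional set by following each geodesic up to its first branching time. Next we derive the reduced differential inequality for Jacobians from Lebesgue differentiation, a lemma of Fuglede type \cite{Fu}, and a contact set argument in the spirit of Jensen's lemma \cite{Je}. Finally we improve $n$ to $n-1$. This step rests on ideas of \cite{CM}: propagated Kantorovich potentials, a change-of-variables formula and a third-order inequality. It also uses the affine stretching along rays from \cite{CS,CMo2}. We prove all of these in full. The argument is short because the change of variables reduces to the area formula on the line, and because the factor $Y=e^y$ is a lower envelope of densities of rays.

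Section~\ref{sec:prelim} contains the definitions. Sections~\ref{sec:density}, \ref{sec:reduced} and \ref{sec:LY} carry out the three steps. Two lemmas on functions of one variable are proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Optimal Transport}
Throughout, $(X,d,\m)$ is as in Theorem~\ref{thm:main}. Full support is no restriction in the setting of \cite{Li}, see \cite[Remark 2.4]{Li}. Balls are open, and $\m_A=\m\llcorner A/\m(A)$. We write $\geo(X)$ for the constant speed geodesics $\gamma\colon[0,1]\to X$, $\ell=\ell(\gamma)$ for the length, $\bar\gamma$ for the reversed curve, and $e_t(\gamma)=\gamma_t$. The absolutely continuous elements of $\p_2(X)$ form $\p_2(X,\m)$, and $\optgeo(\mu_0,\mu_1)$ is the set of optimal dynamical plans for the cost $d^2/2$. For such a plan $\nu$ we put $\mu_t=(e_t)_\#\nu$ and let $\rho_t$ be the density of the absolutely continuous part of $\mu_t$, chosen jointly Borel in $(t,x)$.

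We use the following standard facts \cite[Chapters 4, 5 and 7]{Vi}. Optimality is preserved by restriction to a time interval and by multiplication with a density. A compactly supported coupling is optimal if and only if its support is cyclically monotone. Equivalently, there are continuous \emph{Kantorovich potentials} $\varphi,\psi$ on the supports of its marginals with $\varphi(x)+\psi(y)\le d^2(x,y)/2$, and with equality on its support. A geodesic with endpoints in $B_R(o)$ stays in $B_{2R}(o)$. If $\gamma_t=\eta_t$ for some $t\in(0,1)$, then
\begin{equation}\label{eq:cross}
d^2(\gamma_0,\eta_1)+d^2(\eta_0,\gamma_1)\le\ell(\gamma)^2+\ell(\eta)^2,
\end{equation}
with equality only if $\ell(\gamma)=\ell(\eta)=d(\gamma_0,\eta_1)$.

For $\mu=\rho\m+\mu^{\perp}$ let $\E_N(\mu)=\int\rho^{1-1/N}\d\m$. By H\"older's inequality,
\begin{equation}\label{eq:holder}
\E_N(\mu)\le\m(\{\rho>0\})^{1/N}.
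\end{equation}
The functional $\E_N$ is weakly upper semicontinuous on the probability measures supported in a fixed compact set \cite[Lemma 1.1]{St}.

A set of geodesics is \emph{non-branching} if two of its elements which agree on some $[0,t]$, $t>0$, are equal. An open set $V$ is \emph{e.n.b.} if every optimal plan between elements of $\p_2(X,\m)$ whose geodesics lie in $V$ is concentrated on a Borel non-branching set. The space is \emph{locally e.n.b.} if it is covered by such sets.

\subsection{Curvature-Dimension Conditions}
For a bounded Borel function $\kappa$ on $[0,1]$, let $\mathfrak s$ solve $\mathfrak s''+\kappa\mathfrak s=0$, $\mathfrak s(0)=0$, $\mathfrak s'(0)=1$. Put $\sigma_\kappa(t)=\mathfrak s(t)/\mathfrak s(1)$ if $\mathfrak s>0$ on $(0,1]$, and $\sigma_\kappa(t)=\infty$ otherwise. For $t\in(0,1)$ and $\kappa(s)=\ell(\gamma)^2k(\gamma_s)$ define
\[
\sigma^{(t)}_{k,N}(\gamma)=\sigma_{\kappa/N}(t),\qquad
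\tau^{(t)}_{k,N}(\gamma)=t^{1/N}\sigma_{\kappa/(N-1)}(t)^{1-1/N}.
\]
For $k\equiv K$ these are the usual coefficients, and we also write $\tau^{(t)}_{K,N}(\ell)$. Let $g(t,s)=\min\{s,t\}(1-\max\{s,t\})\le s(1-s)$. For small $\kappa$ we have $\sigma_\kappa(t)=t+\int_0^1g(t,s)\kappa(s)\sigma_\kappa(s)\d s$. Hence, as $\ell\to0$ with $k$ bounded, both $\sigma^{(t)}_{k,N}(\gamma)$ and $\tau^{(t)}_{k,N}(\gamma)$ equal
\begin{equation}\label{eq:expand}
t+\frac{\ell^2}{N}\int_0^1g(t,s)\,s\,k(\gamma_s)\d s+O(t\ell^4).
\end{equation}
In particular $2\tau^{(1/2)}_{K,N}(\ell)=1+K\ell^2/(8N)+O(\ell^4)$.

\begin{definition}
$X$ verifies $\cd(k,N)$ if for all $\mu_0,\mu_1\in\p_2(X,\m)$ there is $\nu\in\optgeo(\mu_0,\mu_1)$ such that, for all $t\in(0,1)$ and $N'\ge N$, we have $\mu_t\ll\m$ and
\begin{equation}\label{eq:CD}
\E_{N'}(\mu_t)\ge\int\Big[\tau^{(1-t)}_{k,N'}(\bar\gamma)\rho_0(\gamma_0)^{-1/N'}+\tau^{(t)}_{k,N'}(\gamma)\rho_1(\gamma_1)^{-1/N'}\Big]\d\nu(\gamma).
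\end{equation}
The $\cd(k,N)$ inequality \emph{holds in} an open set if this is true for $N'=N$ and for $\mu_0,\mu_1$ compactly supported in that set. If such sets cover $X$, we say that $X$ verifies $\cd_{\loc}(k,N)$. The starred conditions have $\sigma$ in place of $\tau$.
\end{definition}

\begin{definition}\label{def:point}
$X$ verifies $\cd(K,N)$ \emph{at} $x$ if there are $r_j\downarrow0$ and $\varepsilon_j\to0$ such that, for all $\mu_0,\mu_1\in\p_2(X,\m)$ compactly supported in $B_{r_j}(x)$, some $\nu\in\optgeo(\mu_0,\mu_1)$ satisfies
\[
\E_N(\mu_{1/2})\ge\int\tau^{(1/2)}_{K,N}(\ell)\Big[\rho_0(\gamma_0)^{-1/N}+\rho_1(\gamma_1)^{-1/N}\Big]\d\nu-\varepsilon_jr_j^2\,\m(B_{r_j}(x))^{1/N}.
\]
\end{definition}

\subsection{Admissible Spaces}
Let $M\in(1,\infty)$. The \emph{defect} $\delta_M(V)\in[0,\infty]$ of an open set $V$ is the infimum of the $\delta\ge0$ with the following property. For all $\mu_0,\mu_1\in\p_2(X,\m)$ compactly supported in $V$ and each $t\in(0,1)$, some $\nu\in\optgeo(\mu_0,\mu_1)$ satisfies
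\begin{equation}\label{eq:defect}
\E_M(\mu_t)\ge e^{-\delta}\big((1-t)\E_M(\mu_0)+t\,\E_M(\mu_1)\big).
\end{equation}
The defect increases with $V$. By \eqref{eq:expand}, a $\cd(k,M)$ or $\cd^*(k,M)$ inequality near $x$ gives $\delta_M(B_r(x))=O(r^2)$.

A set is \emph{thin} if, for every $\varepsilon>0$, it is covered by countably many balls $B_{r_i}(x_i)$ with $r_i<\varepsilon$ and $\sum_i\m(B_{5r_i}(x_i))/r_i<\varepsilon$. For a locally doubling measure this means that its codimension-one Hausdorff measure vanishes. Thin sets are $\m$-null. A set is \emph{$M$-negligible} if it has such covers with only
\begin{equation}\label{eq:negl}
\sum_i\frac{\m(B_{5r_i}(x_i))}{r_i}\,\min\Big\{1,\frac{\delta_M(B_{5r_i}(x_i))}{r_i}\Big\}<\varepsilon .
\end{equation}
Finally, put $A_{t,y}=\{\gamma_t:\gamma\in\geo(X),\ \gamma_0\in A,\ \gamma_1=y\}$.

\begin{definition}\label{def:adm}
$X$ is \emph{admissible} if every point has an open neighborhood $U$ such that, for some $c\in(0,1)$ and $M\in(1,\infty)$:
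\begin{itemize}
\item[(A1)] $\m(A_{t,y})\ge c\,\m(A)$ for all compact $A\subset U$, $y\in U$ and $t\in[0,\frac12]$;
\item[(A2)] the set $S_U=\{x\in U:\liminf_{r\to0}r^{-2}\delta_M(B_r(x))=\infty\}$ is $M$-negligible;
\item[(A3)] the set of points of $U$ without an e.n.b. neighborhood is thin.
\end{itemize}
\end{definition}

Condition (A1) is a local form of the non-degeneracy condition of \cite{CH,Kell}, with an arbitrarily small constant. It follows from $\mcp(K',N')$, which gives $\m(A_{t,y})\ge\m(A)\inf_{x\in A}\tau_{K',N'}^{(1-t)}(d(x,y))^{N'}$.

\begin{lemma}\label{lem:basic}
If {\rm(A1)} holds near every point, then $\m$ is locally doubling and $X$ is proper and geodesic. If every point has a neighborhood with finite defect, then {\rm(A1)} holds near every point.
\end{lemma}

\begin{proof}
Taking $t=\frac12$ and compact $A\subset B_{2r}(y)\subset U$ gives $\m(B_r(y))\ge c\,\m(B_{2r}(y))$. So small balls are totally bounded, and the Hopf--Rinow theorem applies.

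Now let $\delta_M(U)<\delta<\infty$. By \eqref{eq:defect} and \eqref{eq:holder}, the $t$-intermediate points between $A$ and $\overline{B_\varepsilon(y)}$ have measure at least $e^{-M\delta}(1-t)^M\m(A)$. For small $\varepsilon$ this gives the same doubling estimate, so $X$ is proper. These sets are then compact and decrease to $A_{t,y}$ as $\varepsilon\downarrow0$.
\end{proof}

This justifies the example of admissible spaces given in the introduction. It also shows that the Lebesgue differentiation theorem holds on admissible spaces \cite[Section 3.4]{HKST}.

\section{Density Functions on Admissible Spaces}\label{sec:density}

From here until Section~\ref{sec:proofs}, $X$ is admissible.

\subsection{Optimal Maps}
We first recall the mixing argument of \cite{RS}. Let $\nu$ be an optimal plan between absolutely continuous measures whose geodesics lie in an e.n.b. open set, and let $t\in(0,1)$. Then
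\begin{equation}\label{eq:mix}
\gamma\text{ is $\nu$-a.e. a Borel function of }\gamma_t .
\end{equation}
Indeed, glue the laws of $\gamma|_{[0,t]}$ and $\gamma|_{[t,1]}$ independently given $\gamma_t$. By cyclic monotonicity and \eqref{eq:cross}, the result is again an optimal plan. Under it the past determines the future and, by time reversal, the future determines the past. So both conditional laws are Dirac masses.

Call $B_R(o)$ \emph{good} if $B_{4R}(o)$ is e.n.b. and $\exp(-M\delta_M(B_{4R}(o)))>\frac34$ for some $M$.

\begin{lemma}\label{lem:good}
Let $B=B_R(o)$ be good, and let $\Gamma\subset B\times B$ be compact and cyclically monotone. Then for $\m$-a.e. $x$ there is at most one $y$ with $(x,y)\in\Gamma$.
\end{lemma}

\begin{proof}
Otherwise there are a compact set $A$ with $\m(A)>0$, disjoint compact sets $Y_1,Y_2\subset B$, and Borel maps $F_i\colon A\to Y_i$ with graphs in $\Gamma$. Let $\varphi,\psi$ be potentials for the average of the two couplings $(\mathrm{id},F_i)_\#\m_A$, and let $G$ be the set of geodesics with $\varphi(\gamma_0)+\psi(\gamma_1)=\ell^2/2$. For a probability measure $\mu\ll\m_A$, every element of $\optgeo(\mu,(F_i)_\#\mu)$ is concentrated on $G$. Fix $s<1$ so close to $1$ that the geodesics of $G$ ending in $Y_1$ and in $Y_2$ occupy disjoint sets at time $s$.

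Approximate $(F_i)_\#\mu$ by absolutely continuous measures compactly supported in $B$. By \eqref{eq:defect}, compactness and upper semicontinuity, some plan in $\optgeo(\mu,(F_i)_\#\mu)$ has $\E_M(\mu_s)>0$. A non-zero restriction of it is therefore absolutely continuous at time $s$. Apply this first with $i=1$ and $\mu=\m_A$. Apply it again with $i=2$, taking for $\mu$ the normalized initial marginal of the restriction just obtained. After reweighting by functions of $\gamma_0$ and shrinking $A$, we have two plans on $G$ which start from $\m_A$. Their marginals $\mu^1,\mu^2$ at time $s$ are absolutely continuous, mutually singular and compactly supported in $B_{2R}(o)$.

The average of these two plans, restricted to $[0,s]$, is optimal. Comparing costs, $\frac12(\nu^1+\nu^2)$ is optimal for \emph{any} $\nu^i\in\optgeo(\m_A,\mu^i)$, and its geodesics lie in $B_{4R}(o)$. By \eqref{eq:mix}, the measures $(e_t)_\#\nu^1$ and $(e_t)_\#\nu^2$ are mutually singular. By \eqref{eq:defect} and \eqref{eq:holder}, we can choose $\nu^i$ so that the density of $(e_t)_\#\nu^i$ is positive on a set of measure at least $\frac34(1-t)^M\m(A)$. Thus the $3Rt$-neighborhood of $A$ has measure at least $\frac32(1-t)^M\m(A)$. This is false for small $t$, because $A$ is compact.
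\end{proof}

Now let $U,c,M$ be as in Definition~\ref{def:adm} and $B_{2R}(o)\subset U$. Let $A,Y\subset B_R(o)$ be non-empty compact sets and $\psi\in C(Y)$. Denote by $G(A,Y)$ the set of geodesics such that $\gamma_0\in A$ and $\gamma_1$ minimizes $d^2(\gamma_0,\cdot)/2-\psi$ on $Y$. It is compact, and $(e_s,e_t)(G(A,Y))$ is cyclically monotone for all $s<t$. Iterating (A1) gives $\m(A_{t,y})\ge c(t)\m(A)$ for $y\in Y$ and $t\in[0,1)$, where $c(t)$ is positive, non-increasing, and equal to $c$ on $[0,\frac12]$.

\begin{lemma}\label{lem:local}
Almost every point of $A$ is the initial point of exactly one geodesic of $G(A,Y)$. If a measure $\nu$ on $G(A,Y)$ satisfies $(e_0)_\#\nu\le\m$, then $(e_t)_\#\nu\le\m/c(t)$ for all $t<1$.
\end{lemma}

\begin{proof}
\textbf{Up to the first branching time.} Assume for the moment that, for some $\vartheta>0$,
\begin{equation}\label{eq:vol}
\m\big(e_t(G(A',Y))\big)\ge\vartheta c(t)\,\m(A')\qquad\text{for all compact }A'\subset A\text{ and }t<1 .
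\end{equation}
Choose $\gamma^x\in G(A,Y)$ starting at $x$, in a Borel way. Let $t_*(x)$ be the largest $t\le1$ such that all geodesics of $G(A,Y)$ starting at $x$ agree on $[0,t]$. The sets $\{t_*<t\}$ are $\sigma$-compact, so $t_*$ is Borel. Applying \eqref{eq:vol} to compact subsets gives, for every Borel set $E$,
\begin{equation}\label{eq:compr}
\m(\{x\in A:t_*(x)\ge t,\ \gamma^x_t\in E\})\le\frac{\m(E)}{\vartheta c(t)} .
\end{equation}

Let $Z$ be the set of points of $U$ which lie in no good ball. If $x\in Z$ has an e.n.b. neighborhood, then every ball containing $x$ has defect at least $M^{-1}\log\frac43$. Such points belong to $S_U$, and for small balls containing one of them the minimum in \eqref{eq:negl} equals $1$. So $Z$ is thin, by (A2) and (A3).

Fix $\eta>0$ and suppose $\eta\le t_*(x)\le1-\eta$. If $\gamma^x|_{[0,t_*(x)]}$ meets a ball $B_r(z)$ with $r<2R\eta$, it spends time at least $r/(2R)$ in $B_{2r}(z)$. Integrating \eqref{eq:compr} in $t$, the set of such $x$ has measure at most $C_\eta\m(B_{2r}(z))/r$. Since $Z$ is thin and null, $\gamma^x([0,t_*(x)])$ avoids $Z$ for a.e. $x$ with $t_*(x)<1$.

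Cover $U\setminus Z$ by the interiors of countably many closed balls $\bar B$, each contained in a good ball. For $x$ as above, one of these interiors contains $\gamma^x_{t_*(x)}$. Hence there are rationals $s\le t_*(x)<t$ such that $\gamma^x_s$ has two distinct partners in $(e_s,e_t)(G(A,Y))\cap(\bar B\times\bar B)$. For fixed $s,t,\bar B$ this happens only for a null set of $x$, by Lemma~\ref{lem:good} and \eqref{eq:compr}. Therefore $t_*=1$ a.e. In view of \eqref{eq:compr}, it remains to prove \eqref{eq:vol} with $\vartheta=1$.

\textbf{Finitely many targets.} If $Y$ is finite, \eqref{eq:vol} holds with $\vartheta=1/\#Y$, so $t_*=1$ a.e. Choose compact sets $A^y\subset A'$, $y\in Y$, of points whose unique geodesic ends at $y$, with total measure close to $\m(A')$. The sets $(A^y)_{t,y}$ are pairwise disjoint. Indeed, if two of these geodesics satisfy $\gamma_t=\eta_t$, then by \eqref{eq:cross} the point $\eta_1$ is also a minimizer for $\gamma_0$, so $\eta_1=\gamma_1$. Summing over $y$ gives \eqref{eq:vol} with $\vartheta=1$.

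\textbf{General targets.} As in \cite{CH}, take increasing finite sets $Y_j$ with dense union in $Y$. Limits of geodesics from $G(A',Y_j)$, $j\to\infty$, belong to $G(A',Y)$. So $e_t(G(A',Y_j))$ eventually lies in any given neighborhood of the compact set $e_t(G(A',Y))$, and \eqref{eq:vol} passes to the limit.
\end{proof}

\begin{proposition}\label{prop:maps}
For $\mu_0,\mu_1\in\p_2(X,\m)$, the set $\optgeo(\mu_0,\mu_1)$ has exactly one element $\nu$. For every $t$ we have $\mu_t\ll\m$, and $e_t$ is injective on a Borel set of full $\nu$-measure. In particular $X$ is e.n.b. Moreover, $\nu$ is concentrated on a countable union of compact sets $H$ with
\begin{equation}\label{eq:bc}
(e_t)_\#(\nu\llcorner H)\le C_H\,\m\qquad\text{for all }t\in[0,1].
\end{equation}
\end{proposition}

\begin{proof}
Optimal plans exist because $X$ is proper and geodesic. Let $\nu$ be one, and let $G\subset\geo(X)$ be compact. Cover the union of its curves by finitely many balls $B_{R_i/2}(o_i)$ such that Lemma~\ref{lem:local} applies in $B_{R_i}(o_i)$. Take $\eta>0$ with $\eta\max_G\ell<\min_iR_i/2$. For $0<|t-s|\le\eta$, restrict $\nu$ to $\{\gamma\in G:d(\gamma_s,o_i)\le R_i/2\}$ and to the times from $s$ to $t$. The resulting plan is concentrated on a set of the form $G(A,Y)$.

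Suppose $\nu\llcorner G$ is absolutely continuous at time $s$. By Lemma~\ref{lem:local} it is then absolutely continuous at all times strictly between $s$ and $t$, and $\gamma_s$ a.e. determines $\gamma$ between $s$ and $t$. Starting from $s=0$, we get absolute continuity at all times. Iterating in both directions, each $e_s$ is injective on $G$ outside a null set. Both properties pass to increasing unions of compact sets. Uniqueness follows by applying the injectivity of $e_0$ to the average of two optimal plans.

Finally take $0=s_0<\dots<s_p=1$ with mesh at most $\eta$, and let $H\subset G$ be a compact set on which all $\rho_{s_i}(\gamma_{s_i})$ are bounded. Each $t$ lies in the first half of some interval $[s_i,s_{i+1}]$, run in one of the two directions. So Lemma~\ref{lem:local} gives \eqref{eq:bc}.
\end{proof}

\subsection{Jacobians}
From now on, a \emph{plan} is an optimal dynamical plan between elements of $\p_2(X,\m)$. Put $J_\gamma(t)=1/\rho_t(\gamma_t)$. By the injectivity of $e_t$, the plan $\nu\llcorner H/\nu(H)$ has Jacobian $\nu(H)J_\gamma(t)$. For an open set $V$, an exponent $M$ and fixed $0\le a<t<b\le1$, it follows that
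\begin{equation}\label{eq:path}
J_\gamma(t)^{\frac1M}\ge e^{-\delta_M(V)}\Big(\frac{b-t}{b-a}J_\gamma(a)^{\frac1M}+\frac{t-a}{b-a}J_\gamma(b)^{\frac1M}\Big)
\end{equation}
for $\nu$-a.e. $\gamma$ with $\gamma_a,\gamma_b\in V$. Indeed, otherwise the reverse strict inequality holds with some $\delta>\delta_M(V)$ on a compact set of positive measure. The normalized restriction of $\nu$ to this set and to $[a,b]$ is the only plan between its marginals, and it violates \eqref{eq:defect}.

Let $f$ be a continuous function on an open interval $I$. Denote by $\omega_f(t,r)$ the supremum of $(1-\lambda)f(a)+\lambda f(b)-f((1-\lambda)a+\lambda b)$ over $a,b\in I\cap(t-r,t+r)$ and $\lambda\in[0,1]$. Call $f$ \emph{admissible} if, for every $\varepsilon>0$, the set
\[
Z_f=\{t\in I:\liminf_{r\to0}r^{-2}\omega_f(t,r)=\infty\}
\]
is covered by countably many intervals $(t_i-r_i,t_i+r_i)$ with $r_i<\varepsilon$ and $\sum_i\omega_f(t_i,2r_i)/r_i<\varepsilon$.

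\begin{proposition}\label{prop:J}
Let $\nu$ be a plan. After a modification on a $\nu$-null set for each $t$, the function $J_\gamma(t)$ is jointly Borel and has the following properties for $\nu$-a.e. $\gamma$. It is positive, continuous on $(0,1)$, and lower semicontinuous at $0$ and $1$. It is constant if $\ell(\gamma)=0$. The function $\log J_\gamma$ is admissible in a neighborhood of each $t\in(0,1)$.
\end{proposition}

\begin{proof}
For constant curves, restrict $\nu$ to them. Assume now $\ell(\gamma)>0$. Cover $X$ by countably many sets $U$ as in Definition~\ref{def:adm}, each with its exponent $M$. For each $U$ take covers $B_{r_{ij}}(x_{ij})$ of $S_U$ satisfying \eqref{eq:negl} with $\varepsilon=2^{-j}$, and put $\delta_{ij}=\delta_M(B_{5r_{ij}}(x_{ij}))$.

Let $H$ be as in \eqref{eq:bc}. A curve of $H$ which meets $B_r(x)$, $r<1$, spends time at least $r/C$ in $B_{2r}(x)$. So these curves have measure at most $C'\m(B_{2r}(x))/r$. Let $\Sigma_j(\gamma)$ be the sum of $\min\{1,\delta_{ij}/r_{ij}\}$ over those $i$ for which $\gamma$ meets $B_{r_{ij}}(x_{ij})$. Then $\int_H\Sigma_j\d\nu\le C'2^{-j}$, so $\Sigma_j\to0$ a.e. Once $\Sigma_j(\gamma)<1$, the truncation at $1$ is inactive. Hence for a.e. $\gamma$
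\begin{equation}\label{eq:fuglede}
\lim_{j\to\infty}\ \sum_{i:\ \gamma\text{ meets }B_{r_{ij}}(x_{ij})}\delta_{ij}/r_{ij}=0 .
\end{equation}
In particular $\delta_M(B_r(\gamma_t))\to0$ as $r\to0$ whenever $\gamma_t\in U$, whether or not $\gamma_t\in S_U$.

For a.e. $\gamma$, \eqref{eq:path} holds for all the exponents above, all rational $a<t<b$, and all unions $V$ of two sets from a countable base. By monotonicity of the defect it then holds for all open $V$. Fix $t_0\in(0,1)$ and $\varepsilon>0$. Choose rationals $a<t_0<b$ such that $\gamma([a,b])$ lies in a ball of defect less than $\varepsilon$. For rationals $s<t$ in $(a,b)$, \eqref{eq:path} gives
\[
e^{-\varepsilon}\,\frac{b-t}{b-s}\le\Big(\frac{J_\gamma(t)}{J_\gamma(s)}\Big)^{1/M}\le e^{\varepsilon}\,\frac{t-a}{s-a}.
\]
So $\log J_\gamma$ extends continuously from the rationals to $(0,1)$. The left inequality with $s=0$ and the right one with $t=1$ give semicontinuity at the endpoints. Adjoining a given $t$ to the rationals shows that the extension equals $1/\rho_t(\gamma_t)$ a.e.

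Let $f=\log J_\gamma$ on an interval $I$ with $\gamma(I)\subset U$. By \eqref{eq:path} and concavity of the logarithm, $\omega_f(t,r)\le M\delta_M(B_{\ell r}(\gamma_t))$. So $\gamma(Z_f)\subset S_U$. If $\gamma_{t_i}\in B_{r_{ij}}(x_{ij})$ with $t_i\in I$, then $\gamma$ visits this ball only at times within $2r_{ij}/\ell$ of $t_i$, and $\omega_f(t_i,4r_{ij}/\ell)\le M\delta_{ij}$. By \eqref{eq:fuglede}, $f$ is admissible.
\end{proof}

\section{From Pointwise Bounds to the Reduced Inequality}\label{sec:reduced}

Fix $k$ and $n$ as in Theorem~\ref{thm:LY}. Call $(p,q)\in\R^2$ a \emph{subjet} of $f$ at $t$ if $f(t+h)\ge f(t)+ph+qh^2/2$ for all small $|h|$. The curvature hypothesis will enter only through the following property.
\begin{itemize}
\item[(P)] For every plan $\nu$ and $\nu\otimes\Leb$-a.e. $(\gamma,t)$, every subjet $(p,q)$ of $\log J_\gamma$ at $t$ satisfies $q+p^2/n(\gamma_t)+k(\gamma_t)\ell^2\le0$.
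\end{itemize}

\begin{proposition}\label{prop:P}
If $X$ verifies $\cd(k(x),n(x))$ at $\m$-a.e. $x$, then {\rm(P)} holds.
\end{proposition}

\begin{proof}
\textbf{A uniform violation.} Suppose that (P) fails for $\nu$. For $i\in\mathbb N$ consider the pairs $(\gamma,t)$ such that $\ell\le i$, $J_\gamma(t)\ge1/i$, and some $(p,q)\in[-i,i]^2$ satisfies both the subjet inequality for $|h|\le1/i$ and
\[
q+p^2/n(\gamma_t)+k(\gamma_t)\ell^2\ge2/i .
\]
These sets are analytic, hence measurable, and one of them has positive measure. By Fubini's theorem, one of its $t$-sections contains a compact set $H$ with $\nu(H)>0$. Shrinking $H$, we may assume \eqref{eq:bc} and, by Lusin's theorem, that $k$ and $n$ are continuous on $e_t(H)$.

Let $x\in e_t(H)$, $K=k(x)$ and $N=n(x)$. For $\gamma\in H$ with $\gamma_t$ close to $x$ we have $q+p^2/N+K\ell^2\ge1/i$. The subjet inequality gives
\[
J_\gamma(t-h)^{1/N}+J_\gamma(t+h)^{1/N}\ge2J_\gamma(t)^{1/N}e^{qh^2/(2N)}\cosh(ph/N).
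\]
Together with \eqref{eq:expand}, this shows that for small $h>0$, uniformly in these $\gamma$,
\begin{equation}\label{eq:viol}
\tau^{(1/2)}_{K,N}(2h\ell)\Big[J_\gamma(t-h)^{1/N}+J_\gamma(t+h)^{1/N}\Big]\ge\Big(1+\frac{h^2}{4Ni}\Big)J_\gamma(t)^{1/N}.
\end{equation}

\textbf{Differentiation.} Choose $x\in e_t(H)$ at which $\cd(k(x),n(x))$ holds, and which is a Lebesgue point, with positive value, of the density of $(e_t)_\#(\nu\llcorner H)$. Put $H_r=\{\gamma\in H:d(\gamma_t,x)\le r/4\}$. By doubling, $\nu(H_r)\ge c_0\m(B_r(x))$ for small $r$, with $c_0>0$.

Let $r=r_j$ be as in Definition~\ref{def:point} and $h=r/(2i)$. The normalized restriction of $\nu$ to $H_r$ and to $[t-h,t+h]$ has marginals compactly supported in $B_r(x)$, and it is the only plan between them. Its midpoint has entropy $\E_N\ge(\nu(H_r)/i)^{1/N}$. Integrating \eqref{eq:viol} and comparing with Definition~\ref{def:point}, we obtain
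\[
\frac{r^2}{16Ni^3}\Big(\frac{c_0\,\m(B_r(x))}{i}\Big)^{1/N}\le\varepsilon_j\,r^2\,\m(B_r(x))^{1/N}.
\]
This is false for large $j$.
\end{proof}

Let $\beta\ge0$ and $\kappa$ be Borel functions on an open interval, with $\kappa$ bounded. We say that $f''+\beta(f')^2+\kappa\le0$ holds \emph{weakly} if $f$ is locally semiconcave and the inequality holds a.e. Since the singular part of $f''$ is non-positive, it then holds in distributions, and $f-\|\kappa\|_\infty t^2/2$ is concave.

\begin{proposition}\label{prop:reduced}
Assume {\rm(P)}. For every plan $\nu$ and $\nu$-a.e. $\gamma$, the function $f=\log J_\gamma$ satisfies
\[
f''+\frac{(f')^2}{n(\gamma_t)}+k(\gamma_t)\ell^2\le0\qquad\text{weakly on }(0,1).
\]
\end{proposition}

\begin{proof}
The claim is local in $t$. It follows from Proposition~\ref{prop:J} and Lemma~\ref{lem:contact}.
\end{proof}

\section{From the Reduced Inequality to $\cd(k,N)$}\label{sec:LY}

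\begin{theorem}\label{thm:P}
An admissible space with property {\rm(P)} satisfies the conclusion of Theorem~\ref{thm:LY}. If $n\equiv N$, it verifies $\cd(k,N)$.
\end{theorem}

Both assertions will be proved along almost every geodesic of a plan $\nu$, and constant curves are trivial. By inner regularity and restriction, we may assume that the support $G$ of $\nu$ is compact and that $\ell>0$ on $G$.

\subsection{Intermediate-time Kantorovich Potentials}
Let $\varphi,\psi$ be potentials for $\nu$, and put
\[
\varphi_t(x)=\max_{z\in e_0(G)}\Big[\varphi(z)-\frac{d^2(x,z)}{2t}\Big],\qquad0<t<1 .
\]
The function $t\mapsto t\varphi_t(x)$ is convex. The triangle and Cauchy--Schwarz inequalities give
\begin{equation}\label{eq:HL}
\varphi_s(x)-\varphi_t(x')\le\frac{d^2(x,x')}{2(t-s)}\qquad(s<t),
\end{equation}
and, for $\gamma\in G$ and $t,t'\in(0,1)$,
\begin{equation}\label{eq:sandwich}
\varphi(\gamma_0)-\frac{t^2\ell^2}{2t'}\le\varphi_{t'}(\gamma_t)\le\frac{(1-t)^2\ell^2}{2(1-t')}-\psi(\gamma_1),
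\end{equation}
with equalities at $t'=t$.

Let $D=\{(\gamma_t,t):\gamma\in G,\ 0<t<1\}$, with sections $D_x\subset(0,1)$. By \eqref{eq:sandwich}, at $(x,t)\in D$ we have
\[
\varphi_{t'}(x)=\varphi_t(x)+(t'-t)\ell^2/2+O((t'-t)^2),
\]
locally uniformly in $t,t'$. So $\ell$ is a function of $(x,t)\in D$, continuous by compactness of $G$. Adding the expansions at two points of $D_x$ shows that $\ell^2$ is locally Lipschitz on $D_x$. Define a Borel function $u(x,t)$ on the part of $D$ where there is an expansion
\[
\varphi_{t+\alpha}(x)=\varphi_t(x)+\frac{\ell^2}{2}\big(\alpha-u(x,t)\alpha^2\big)+o(\alpha^2).
\]
Convex functions are twice differentiable a.e. Hence, for every $x$ and a.e. $t\in D_x$, $u(x,t)$ exists and $\partial_t(\ell^2/2)=-\ell^2u$ along $D_x$. By \eqref{eq:sandwich},
\begin{equation}\label{eq:ubound}
-1/(1-t)\le u(x,t)\le1/t .
\end{equation}
Since $\mu_t\ll\m$, Fubini's theorem shows that $u_\gamma(t)=u(\gamma_t,t)$ exists for $\nu\otimes\Leb$-a.e. $(\gamma,t)$. The next lemma is the third-order inequality of \cite{CM}.

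\begin{lemma}\label{lem:L}
For $\nu$-a.e. $\gamma$, the function $L(t)=\exp\int_{1/2}^tu_\gamma$ is concave on $(0,1)$.
\end{lemma}

\begin{proof}
Let $s<t$ be times at which $u=u_\gamma$ exists. By \eqref{eq:HL},
\[
\varphi_{s+\alpha}(\gamma_s)-\varphi_{t+b\alpha}(\gamma_t)\le\frac{(t-s)^2\ell^2}{2(t-s+(b-1)\alpha)} .
\]
The two sides agree to first order in $\alpha$. The second order gives $u(t)b^2\le u(s)+(b-1)^2/(t-s)$ for all $b\in\R$. With $b=1$ we see that $u$ is non-increasing. With $b=1+(t-s)u(s)$, which is positive by \eqref{eq:ubound}, we get $u(t)-u(s)\le-(t-s)u(s)u(t)$. Thus $u'+u^2\le0$ a.e. and, by monotonicity, in distributions. So $L''=(u'+u^2)L\le0$.
\end{proof}

\subsection{Disintegration along Level Sets}

\begin{proposition}\label{prop:ray}
Fix $s\in(0,1)$ and put $h^s_\gamma(t)=\big(1-(t-s)u_\gamma(t)\big)/\rho_t(\gamma_t)$. For $\nu$-a.e. $\gamma$, the function $\log h^s_\gamma$ agrees a.e. with a function satisfying \eqref{eq:sharp} weakly.
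\end{proposition}

\begin{proof}
\textbf{Change of variables.} The propagated potential $\Phi(x,t)=\varphi_t(x)+(t-s)\ell^2/2$ on $D$ is constant along each $\gamma\in G$:
\[
\Phi(\gamma_t,t)=\varphi_s(\gamma_s)=(1-s)\varphi(\gamma_0)-s\psi(\gamma_1)\eqqcolon a(\gamma).
\]
On $D_x$ it is locally Lipschitz, with derivative $\ell^2(1-(t-s)u)$ a.e. This derivative is positive by \eqref{eq:ubound}.

Moreover, $\Phi(x,\cdot)$ is injective. To see this, let $x=\gamma_t=\eta_{\bar t}$ with $t\le\bar t$. By \eqref{eq:sandwich}, the functions $t'\varphi_{t'}(x)$ and $(t'-1)\varphi_{t'}(x)$ of $t'$ are supported from below at $t$ by lines of slopes $\varphi(\gamma_0)$ and $-\psi(\gamma_1)$. The same holds for $\eta$ at $\bar t$. Hence $\varphi(\gamma_0)\le\varphi(\eta_0)$ and $-\psi(\gamma_1)\le-\psi(\eta_1)$. If $a(\gamma)=a(\eta)$, both are equalities, so $\ell(\gamma)=\ell(\eta)$. The two lines supporting $t'\varphi_{t'}(x)$ then coincide. Their intercepts are $-t^2\ell^2/2$ and $-\bar t^{\,2}\ell^2/2$, so $t=\bar t$.

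Let $D'\subset D$ be the set where $u$ exists and $\rho_t(x)>0$. The set $\Omega=\{(x,\Phi(x,t)):(x,t)\in D'\}$ is Borel, as an injective Borel image. For Borel $F\ge0$, Fubini's theorem and the area formula on each $D'_x$ give
\[
\iint F(\gamma_t,a(\gamma))\,\ell^2h^s_\gamma(t)\d t\d\nu=\int_X\int_{D'_x}F(x,\Phi)\,\partial_t\Phi\d t\d\m=\iint_\Omega F(x,a)\d a\d\m .
\]
In particular the law of $a(\gamma)$ is absolutely continuous. So $\nu=\int\nu_a\d a$, with finite measures $\nu_a$ concentrated on $G_a=\{\gamma\in G:a(\gamma)=a\}$.

Parametrize by arc length: $\gamma[\theta]=\gamma_{s+\theta/\ell}$ for $\theta\in I_\gamma=(-s\ell,(1-s)\ell)$. Put $H_\gamma(\theta)=\ell\,h^s_\gamma(s+\theta/\ell)$ and $e(\gamma,\theta)=\gamma[\theta]$. The last display says that $e_\#(H\,\nu_a\otimes\Leb)=\m\llcorner\Omega_a$ for a.e. $a$, where $\Omega_a$ is the section of $\Omega$. Fix such an $a$, for which also $0<H<\infty$ a.e. By injectivity of $\Phi(x,\cdot)$, for $\gamma\in G_a$ the point $\gamma[\theta]$ determines $t$, and hence $\ell$, $\theta$ and $H_\gamma(\theta)$. Therefore, for every Borel weight $w=w(\ell,\theta)\ge0$,
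\begin{equation}\label{eq:cov}
e_\#(w\,\nu_a\otimes\Leb)=\frac wH\,\m\llcorner\Omega_a .
\end{equation}

\textbf{Optimal plans inside a level.} For $\gamma,\eta\in G_a$ we have
\begin{equation}\label{eq:lip}
d(\gamma[\theta],\eta[\theta'])\ge|\theta-\theta'| .
\end{equation}
Indeed, if $\theta'\le0\le\theta$ correspond to times $t'<t$, then \eqref{eq:HL} and the Cauchy--Schwarz inequality give
\[
d^2(\eta_{t'},\gamma_t)\ge(t-t')\big((s-t')\ell(\eta)^2+(t-s)\ell(\gamma)^2\big)\ge(\theta-\theta')^2 .
\]
If $0\le\theta'\le\theta$, use $d(\gamma[\theta],\eta[\theta'])\ge d(\gamma[\theta],\eta[0])-\theta'$. The other cases are symmetric.

Take rationals $\theta_0<\theta_1<\theta_2$ and $z\notin[\theta_0,\theta_2]$. Let $I=[\theta_0,\theta_1]$, and let $T(\theta)=z+\Lambda(\theta-z)$ be the homothety with $T(\theta_0)=\theta_2$. Note that $\Lambda>0$. Put $T_\lambda=(1-\lambda)\mathrm{id}+\lambda T$ and $G'=\{\gamma\in G_a:I\cup T(I)\subset I_\gamma\}$; membership in $G'$ depends only on $\ell$. If $\nu_a(G')>0$, let $\tilde\nu$ be the normalized image of $(\nu_a\llcorner G')\otimes(\Leb\llcorner I)$ under
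\[
(\gamma,\theta)\mapsto\big(\gamma[T_\lambda\theta]\big)_{\lambda\in[0,1]} .
\]
Since $T$ is increasing, its graph is cyclically monotone in $\R$. By \eqref{eq:lip}, so is the set of endpoints of these geodesics. Hence $\tilde\nu$ is optimal. By \eqref{eq:cov}, all its marginals are absolutely continuous, and for a.e. $(\gamma,\theta,\lambda)$ its Jacobian is a fixed multiple of
\[
(1-\lambda+\lambda\Lambda)\,H_\gamma(T_\lambda\theta)=\frac{|T_\lambda\theta-z|}{|\theta-z|}\,H_\gamma(T_\lambda\theta).
\]

\textbf{Gaining one dimension.} Apply Proposition~\ref{prop:reduced} to $\tilde\nu$, and note that $[\theta,T\theta]\supset[\theta_1,\theta_2]$ for $\theta\in I$. For $\nu_a$-a.e. $\gamma\in G'$, the function $\log H_\gamma(\theta)+\log|\theta-z|$ therefore agrees a.e. on $(\theta_1,\theta_2)$ with an $f$ satisfying $f''+(f')^2/n+k\le0$ weakly. Here $k$ and $n$ are evaluated at $\gamma[\theta]$.

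There are countably many choices of parameters. Given $[\theta_1,\theta_2]\subset I_\gamma$ and $z$ outside it, we have $\gamma\in G'$ when $\theta_0$ is close to $\theta_1$. So for $\nu_a$-a.e. $\gamma$, $\log H_\gamma$ has a locally semiconcave version $y$ on $I_\gamma$, and for a.e. $\theta$
\[
y''-\xi^2+\frac{(y'+\xi)^2}{n}+k\le0\qquad\text{for all }\xi=\frac1{\theta-z},\quad z\in\mathbb Q .
\]
By density this holds for all $\xi\in\R$. The choice $\xi=y'/(n-1)$ gives $y''+(y')^2/(n-1)+k\le0$, which is \eqref{eq:sharp} in the variable $t$.

The property just proved defines a Borel set of curves, since it can be expressed through countably many mollifications of $\log h^s_\gamma$, their derivatives and their limits. Integrating in $a$ completes the proof.
\end{proof}

\subsection{The ``L-Y'' Decomposition}

\begin{proof}[Proof of Theorem~\ref{thm:P}]
Fix $\gamma$ for which Proposition~\ref{prop:J} and Lemma~\ref{lem:L} hold, as well as Proposition~\ref{prop:ray} for all rational $s$. Put $Y=J_\gamma/L$. By concavity of $L$, for a.e. $t$,
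\[
h^s_\gamma(t)=Y(t)\big(L(t)+(s-t)L'(t)\big)\ge Y(t)L(s).
\]
For the continuous version of $h_\gamma^s$ the inequality holds for all $t$. It is an equality at $t=s$, because $L'$ is locally bounded. Thus the function
\[
\inf_{s\in\mathbb Q\cap(0,1)}\ \log\frac{h^s_\gamma(t)}{L(s)}
\]
is finite and equals $\log Y(t)$ at rational $t$. By Lemma~\ref{lem:inf} it satisfies \eqref{eq:sharp} weakly. In particular it is continuous, so it equals $y=\log Y$ everywhere. This proves the first assertion.

Now let $n\equiv N$ and $N'\ge N$. The functions $L$ and $Y$ have finite limits at $0$ and $1$, by concavity and semiconcavity. By Proposition~\ref{prop:J}, $L(i)Y(i)\ge J_\gamma(i)>0$ for $i=0,1$. So $v=Y^{1/(N'-1)}$ is continuous and positive on $[0,1]$. It satisfies $v''+\kappa v\le0$ in distributions, where $\kappa(t)=\ell^2k(\gamma_t)/(N'-1)$.

If $w''+\kappa w=0$, then $v^2(w/v)'$ is non-decreasing on every interval where $w\ge0$. This gives Sturm's comparison: $\sigma_\kappa$ and $\sigma_{\bar\kappa}$ are finite, where $\bar\kappa(t)=\kappa(1-t)$, and
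\[
v(t)\ge\sigma_{\bar\kappa}(1-t)v(0)+\sigma_\kappa(t)v(1).
\]
Also $L(t)\ge(1-t)L(0)+tL(1)$. Since $J_\gamma^{1/N'}=L^{1/N'}v^{1-1/N'}$ on $(0,1)$, H\"older's inequality yields
\[
J_\gamma(t)^{1/N'}\ge\tau^{(1-t)}_{k,N'}(\bar\gamma)J_\gamma(0)^{1/N'}+\tau^{(t)}_{k,N'}(\gamma)J_\gamma(1)^{1/N'} .
\]
This inequality is homogeneous in $J_\gamma$, so it holds a.e. for an arbitrary plan. Integration gives \eqref{eq:CD}.
\end{proof}

\subsection{Proofs of the Main Results}\label{sec:proofs}
Theorem~\ref{thm:LY} and the implication (a)$\Rightarrow$(b) of Theorem~\ref{thm:main} follow from Propositions~\ref{prop:maps} and \ref{prop:P} and Theorem~\ref{thm:P}. The converse implication and Corollary~\ref{cor:var} then follow from the next statement.

\begin{proposition}
Let $X$ be locally e.n.b. and verify $\cd_{\loc}(k,N)$ or $\cd^*_{\loc}(k,N)$. Then $X$ is admissible and verifies $\cd(k(x),N)$ at every Lebesgue point $x$ of $k$.
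\end{proposition}

\begin{proof}
We have $\delta_N(B_r(x))=O(r^2)$ at every point, so $X$ is admissible by Lemma~\ref{lem:basic}. Let $x$ be a Lebesgue point and $K=k(x)$. Let $\nu$ be the plan between two measures compactly supported in a small ball $B_r(x)$. By \eqref{eq:expand}, replacing the coefficients at $t=\frac12$ by $\tau^{(1/2)}_{K,N}(\ell)$ changes the right-hand side of the assumed inequality by at most
\[
Cr^2\int\Big(r^2+\int_0^1s(1-s)|k(\gamma_s)-K|\d s\Big)\Big[J_\gamma(0)^{1/N}+J_\gamma(1)^{1/N}\Big]\d\nu .
\]
The first term contributes $O(r^4)\m(B_r(x))^{1/N}$, by \eqref{eq:holder}. By \eqref{eq:path} and H\"older's inequality, the second contributes at most
\[
Cr^2\int_0^1\!\int|k-K|\,\rho_s^{1-1/N}\d\m\d s\le Cr^2\Big(\int_{B_{2r}(x)}|k-K|^N\d\m\Big)^{1/N}.
\]
Since $k$ is locally bounded and $\m$ is locally doubling, this is $o(r^2)\m(B_r(x))^{1/N}$.
\end{proof}

In \cite{Ket}, $k$ is lower semicontinuous and the coefficients are defined as increasing limits over continuous minorants of $k$. Corollary~\ref{cor:var} extends to such $k$ by uniqueness of the plan and monotone convergence.

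\begin{proof}[Proof of Corollary~\ref{cor:const}]
In case (1), $\delta_N(B_{r_j}(x))=O(r_j^2)$ for every $x$, so $X$ is admissible by Lemma~\ref{lem:basic}. By \eqref{eq:holder}, it verifies $\cd(K,N)$ at every point. Case (2) is immediate. In case (4), $\mcp(K',N')$ gives (A1) and local doubling, so the closed exceptional set is thin. It contains the exceptional sets of (A2), with $M=N$, and of (A3). In these three cases Theorem~\ref{thm:main} applies.

In case (3) we verify (P) with $k\equiv K$, $n\equiv N$, and then use Theorem~\ref{thm:P}. If (P) fails, the first step in the proof of Proposition~\ref{prop:P} gives a time $t$ and a compact set $H$ of positive measure satisfying \eqref{eq:bc}, such that \eqref{eq:viol} holds on $H$ for all small $h$. Shrinking $H$, we may assume that the compact set $E=e_t(H)$ has a distance and measure preserving embedding $\iota$ into an e.n.b. $\cd(K,N)$ space $X'$. Let $E^r$ be the $r$-neighborhood of $E$. By \eqref{eq:bc},
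\[
\nu(\{\gamma\in H:\gamma_{t-h}\notin E\text{ or }\gamma_{t+h}\notin E\})\le2C_H\,\m(E^{Ch}\setminus E)\to0\qquad(h\to0).
\]
Fix a small $h$ for which the remaining curves have positive measure, and restrict $\nu$ to them. The triples $(\iota\gamma_{t-h},\iota\gamma_t,\iota\gamma_{t+h})$ are the endpoints and midpoints of geodesics in $X'$, which can be selected measurably. The resulting plan in $X'$ is optimal by cyclic monotonicity, and it has the same densities at these three times. By Proposition~\ref{prop:maps} it is the only plan between its marginals. So it satisfies \eqref{eq:CD}, contradicting \eqref{eq:viol}.
\end{proof}

\subsection{Sharpness}\label{sec:sharp}
Recall that an interval with the measure $v^{N-1}\Leb$, $v$ continuous, verifies $\cd(0,N)$ if and only if $v$ is concave \cite[Theorem A.2]{CM}.

\textbf{The error term.} In Definition~\ref{def:point}, $o(r^2)$ cannot be replaced by $O(r^2)$. By \eqref{eq:expand}, the modified condition holds in every $\cd(K-1,N)$ space.

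\textbf{Condition (A1).} The space $(\R,|\cdot|,|x|^{N-1}\Leb)$ is non-branching and is $\cd_{\loc}(0,N)$ outside the thin set $\{0\}$. So (A2) and (A3) hold, but $\cd(0,N)$ fails.

\textbf{Condition (A2).} Let $0\le\alpha<1$, and let $\lambda$ be an Ahlfors $\alpha$-regular probability measure on a compact set $S\subset(0,1)$; for $\alpha=0$ take a Dirac mass. Equip $[0,1]$ with $v^{N-1}\Leb$, where $v(x)=1+\int_0^x\lambda([0,z])\d z$. Then (A1) and (A3) hold. The space is $\cd_{\loc}(0,N)$ outside the null set $S$, and it is not $\cd(0,N)$. On a ball of radius $r$, $v$ is affine up to a factor $1+O(r^{1+\alpha})$, so the defect is $O(r^{1+\alpha})$. Covering $S$ by $O(r^{-\alpha})$ balls of radius $r$ keeps the sums in \eqref{eq:negl} bounded. Hence the exponent $2$ in (A2) cannot be lowered, and ``arbitrarily small'' cannot be replaced by ``bounded'' in \eqref{eq:negl}. Since $\log v$ is Lipschitz, the space verifies $\mcp(0,N')$ for large $N'$. So the case $\alpha=0$ shows that Corollary~\ref{cor:const}(4) fails for sets of finite codimension-one measure.

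\textbf{Condition (A3).} Rajala \cite{Ra} constructed a geodesic $\cd_{\loc}(0,4)$ space which verifies no global $\cd(K,N)$ condition. It satisfies (A1) and (A2), so (A3) cannot be omitted. We do not claim that thinness is the weakest possible requirement on the exceptional set in (A3).

\appendix
\section{Functions of One Variable}

Below, $\beta\ge0$ and $\kappa$ are Borel functions on an open interval $I$, and $\kappa$ is bounded.

\begin{lemma}\label{lem:contact}
Let $f$ be continuous and admissible on $I$. Suppose that for a.e. $t$, every subjet $(p,q)$ of $f$ at $t$ satisfies $q+\beta(t)p^2+\kappa(t)\le0$. Then $f''+\beta(f')^2+\kappa\le0$ weakly.
\end{lemma}

\begin{proof}
Let $C>\|\kappa\|_\infty$ and $g=f-Ct^2/2$, so that $\omega_g\le\omega_f$. It suffices to show that $g$ is concave. Indeed, $f$ is then twice differentiable a.e., and $(f'(t),q)$ is a subjet for every $q<f''(t)$.

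Suppose that $g$ is somewhere below its chord over $[a,b]\subset I$. Then there are $\eta>0$ and a non-empty open interval $P$ such that, for $p\in P$, all minimizers of $g(t)-pt$ on $[a,b]$ lie in $[a+\eta,b-\eta]$. Let $E$ be the set of these minimizers. At each of them $f$ has a subjet with $q=C$, so $E$ is null. For $E'\subset E$, let $P(E')$ be the set of $p\in P$ which have a minimizer in $E'$. We claim that for $r<\eta$
\begin{equation}\label{eq:slopes}
\operatorname{diam}P\big(E\cap(t_0-r,t_0+r)\big)\le4\,\omega_f(t_0,2r)/r .
\end{equation}
Let $p_1<p_2$ have minimizers $t_1,t_2$ in this interval, so that $t_1\le t_2$. Put $\tilde g(t)=g(t)-g(t_1)-p_1(t-t_1)$. Then $\tilde g(t_1)=0$, $\tilde g(t_1-r)\ge0$, and
\[
\tilde g(t_2+r)\ge\tilde g(t_2)+(p_2-p_1)r\ge(p_2-p_1)r .
\]
The chord of $\tilde g$ over $[t_1-r,t_2+r]$ thus has height at least $(p_2-p_1)r/4$ at $t_1$. This proves \eqref{eq:slopes}.

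By \eqref{eq:slopes} and admissibility, $P(E\cap Z_f)$ is null. The rest of $E$ is the union over $j\in\mathbb N$ of the sets $E_j$ of those $t\in E$ for which $\omega_f(t,2r)\le jr^2$ for arbitrarily small $r$. Let $O\supset E$ be open. By the Besicovitch covering theorem, $E_j$ is covered with bounded overlap by intervals $(t_i-r_i,t_i+r_i)\subset O$ with $r_i<\eta$ and $\omega_f(t_i,2r_i)\le jr_i^2$. By \eqref{eq:slopes}, $P(E_j)$ has outer measure at most $4j\sum_ir_i\le C'j\,\Leb(O)$. Hence $P(E_j)$ is null. So $P=P(E)$ is null, a contradiction.
\end{proof}

\begin{lemma}\label{lem:inf}
If countably many functions satisfy $f''+\beta(f')^2+\kappa\le0$ weakly on $I$, and their infimum is finite everywhere, then the infimum satisfies it too.
\end{lemma}

\begin{proof}
Let $f_j$ be the minimum of the first $j$ functions. Then $f_j-\|\kappa\|_\infty t^2/2$ is concave. At a.e. point the first two derivatives of $f_j$ agree with those of one of these functions, so $f_j$ satisfies the inequality weakly. The decreasing limit $f$ is semiconcave, $f_j\to f$ locally uniformly, and $f_j'\to f'$ a.e. For a test function $\chi\ge0$, Fatou's lemma lets us pass to the limit in
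\[
\int f_j\chi''\d t+\int\big(\beta(f_j')^2+\kappa\big)\chi\d t\le0 .
\]
Taking the absolutely continuous part of $f''$ finishes the proof.
\end{proof}

\end{document}
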